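\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}\newcommand{\OO}{\mathcal O}\newcommand{\Qb}{\overline{\Q}}
\newcommand{\db}{\bar\partial}\newcommand{\g}{\mathbf g}\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\reg}{reg}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\covol}{covol}

\begin{document}
\title[Beilinson elements on compact Shimura curves]{Beilinson elements on compact Shimura curves and residues of Siegel modular forms}
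\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct classes in $K_2$ of a compact Shimura curve over $\Q$ from functions whose zeros and poles lie in one prescribed Hecke orbit, for instance an orbit of CM points. We express their regulators through $L$--values at $s=2$ and show that they span the first cohomology of the curve.
\end{abstract}
\maketitle

\section{Introduction and statement of results}

Beilinson \cite{Be} (see also \cite{SS}) proved that the value at $s=2$ of the $L$--function of a weight two newform is the regulator of a class in $K_2$ of a modular curve. His classes are norms of Steinberg symbols of functions whose zeros and poles are cusps. A compact Shimura curve has no cusps. Ramakrishnan \cite{Ra} showed that classes with the expected regulators still exist, by transporting Beilinson's classes along an isogeny of Jacobians. That isogeny is obtained by comparing Galois representations, so the argument says nothing about the functions in the resulting symbols.

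This leaves the problem of constructing the classes on the Shimura curve itself, with CM points in place of cusps. It is a basic case of the question of how much motivic cohomology is seen by Ramakrishnan's modular complex, which is generated by special subvarieties (see \cite[Section 1.2.1]{Sr}). Ma \cite{Ma2} recently built a complex of this kind from Borcherds products, and Liu \cite{Li} studies motivic generating functions on unitary Shimura varieties. To our knowledge, no class in $K_2$ of a compact Shimura curve with non--zero regulator has been obtained from special divisors. Here we construct such classes. It turns out that the Hecke orbit of an \emph{arbitrary} point can replace the cusps.

Let $B\subset M_2(\R)$ be an indefinite quaternion division algebra over $\Q$ of discriminant $D$. We write $Q$ for its reduced norm and $B^+$ for the group of elements of positive norm. Let $\OO$ be an Eichler order of level $N$, let $\Gamma=\OO^\times\cap B^+$, and let $X$ be the canonical model over $\Q$ of $\Gamma\backslash\HH$. The \emph{Hecke orbit} of a closed point $P$ of $X$ consists of the images of the points $bz$, where $b\in B^+$ and $z\in\HH$ lies over $P$. On congruence covers of $X_{\Qb}$, consider the rational combinations of symbols $\{u,v\}$ with trivial tame symbols in which all zeros and poles lie over this orbit. We let
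\[
\mathcal B_P\subset K_2(X_{\Qb})
\]
be the space spanned by their norms, and we denote the regulator by $\reg\colon K_2(X_{\Qb})\to H^1(X(\C),\R)$ (see Section \ref{sec:K2}).

Throughout, $\psi$ is a primitive Dirichlet character with $\psi^2=1$, possibly trivial, of conductor $N_\psi$. We also view it as a Galois character. For a newform $f=\sum a_nq^n$ of weight two put $L^*(f,\psi,s)\coloneqq\sum\psi(n)a_nn^{-s}$, summed over $n$ coprime to $DNN_\psi$. The following is our main result. A more precise version is Theorem \ref{thm:main}.

\begin{theorem}\label{thm:intro}
Let $P$ be any closed point of $X$.
\begin{enumerate}
\item Let $\omega\ne0$ be a holomorphic differential on $X$ with the Hecke eigenvalues of a newform $f$, and suppose that $L(f\otimes\psi,1)\neq0$. Then there are $\xi\in\mathcal B_P$ and $\gamma\in H_1(X(\C),\Q)$ such that $\sigma\xi=\psi(\sigma)\xi$ for all $\sigma\in\operatorname{Gal}(\Qb/\Q)$ and
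\[
\int_{X(\C)}\reg(\xi)\wedge\omega=\frac{L^*(f,\psi,2)}{\pi}\int_\gamma\omega\neq0.
\]
\item The space $\reg(\mathcal B_P)$ spans $H^1(X(\C),\R)$.
\end{enumerate}
\end{theorem}

If $P$ is a CM point, then only points with CM by one imaginary quadratic field occur. What is new in comparison with \cite{Ra} is the construction of the symbols and the control of their support. We use neither Beilinson's theorem nor an isogeny to a modular Jacobian. For $\psi=1$ the class $\xi$ is defined over $\Q$, and (1) is the formula predicted by Beilinson, including its rational structure. If $L(f,1)=0$, we obtain this formula only for quadratic twists of $f$. We make no claim about integrality at the bad primes.

\begin{example}
Let $D=14$ and $N=1$. Then $X$ has genus one, and its Jacobian $A$ has conductor $14$ and $L(A,1)\ne0$. Choose for $P$ a point with CM by $\Q(i)$. A real cohomology class is determined by its pairing with $\omega$. Hence Theorem \ref{thm:intro} gives a class $\xi$ over $\Q$, made from functions whose zeros and poles all have CM by $\Q(i)$, with
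\[
0\ne\reg(\xi)\in\frac{L(A,2)}{\pi}\,H^1(X(\C),\Q).
\]
\end{example}

Our argument has three parts. First, we construct a vector--valued meromorphic Siegel modular form $F$ of genus two and weight one. It has a simple pole with prescribed constant residue along the Humbert surface of a real quadratic field $E\subset B$. Its only other pole is along the product locus, where the residue is a finite sum $\sum_jf_j(\tau_1)\otimes f_j'(\tau_2)$ of weakly holomorphic forms of weight zero. These have Borcherds products on $X'\times X'$, for a cover $X'$ of $X$. Since an elliptic function cannot have a single simple pole, the tame symbols of
\[
\sum_j\{\Psi(f_j'),\Psi(f_j)\}
\]
are constant. We remove the constants and restrict to a fibre over $P$. The computation behind this is the contraction with a unary theta function, familiar from pullbacks of Borcherds products \cite{Ma1}.

Second, we attach to $\omega$ a divergence--free vector field on the Siegel upper half--space. It is a theta series, modelled on those of Kudla and Millson \cite{KM}. Stokes' theorem, used much as in \cite{BF}, shows that the contributions of the two polar divisors of $F$ cancel. One of them is the regulator, and the other is a theta integral over a Hilbert modular surface.

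Third, we evaluate the latter integral by the Rankin--Selberg method. It is a residue of the integral of Andrianov and Piatetski-Shapiro for the spinor $L$--function (compare \cite{PS}), but we compute it directly. The result is an $L$--value at $s=2$ times a geodesic period of $\omega$.

Section \ref{sec:prelim} collects the background. The classes are constructed in Section \ref{sec:symbols}, and their regulators are computed in Section \ref{sec:reg}. Section \ref{sec:main} contains the general formula and the deduction of Theorem \ref{thm:intro}.

\section{Preliminaries}\label{sec:prelim}

We write $e(t)=e^{2\pi it}$, $\tau=u+iv\in\HH$, $q=e(\tau)$, and $d\mu(\tau)=du\,dv/v^2$.

\subsection{The group $K_2$ and the regulator}\label{sec:K2}
Let $S$ be a smooth projective variety over $\Qb$ or $\C$, not necessarily connected. All multiplicative groups of functions are tensored with $\Q$. We let $K_2(S)$ be the kernel of the tame symbols on $K_2$ of the ring of rational functions of $S$, tensored with $\Q$. By the Gersten resolution this is $H^0(S,\mathcal K_2)\otimes\Q$, so it has pullbacks. The regulator $\reg\colon K_2(S)\to H^1(S(\C),\R)$ of \cite{Be} commutes with pullbacks and with norms along finite maps of curves. On a curve it is induced by $\{u,v\}\mapsto\log|u|\,d\arg v-\log|v|\,d\arg u$. For a holomorphic differential $\omega$ this gives
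\begin{equation}\label{eq:reg}
\int\reg\Big(\sum_j\{u_j,v_j\}\Big)\wedge\omega=i\sum_j\int\log|u_j|\,\overline{d\log v_j}\wedge\omega.
\end{equation}
A term in which $u_j$ or $v_j$ is locally constant contributes zero.

\subsection{Shimura curves and Hecke curves}
Let $B_f$ be the ring of finite adeles of $B$ and let $K_0=\widehat\OO^\times$. Let $K\subset K_0$ be a principal congruence subgroup for which $\Gamma'\coloneqq B^+\cap K$ is torsion--free, and put
\[
X_K\coloneqq B^+\backslash(\HH\times B_f^\times/K),\qquad X'\coloneqq\Gamma'\backslash\HH.
\]
For $g\in K_0$ the map $z\mapsto[z,g]$ identifies $X'$ with a component of $X_K$, and every component arises in this way. The curve $X_K$, its map to $X$, and its Hecke correspondences are defined over $\Q$. The Galois group acts on the set of components $\widehat\Z^\times/Q(K)$ through the cyclotomic character or its inverse, depending on conventions \cite{Sh1}.

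For $b\in B^+$ let $C_b\coloneqq\{(bw,w):w\in\HH\}$. Its image in $X'\times X'$ is a \emph{Hecke curve}. The normalisation of a Hecke curve is \'etale over both factors. A \emph{Hecke unit} is a rational function on $X'\times X'$ over $\Qb$ whose divisor is supported on Hecke curves.

\begin{lemma}\label{lem:constants}
Let $\xi_0$ be a sum of symbols of Hecke units whose tame symbol along every Hecke curve is constant. Then there are $a_k\in\Qb^\times$ and Hecke units $U_k$ such that $\xi_0+\sum_k\{a_k,U_k\}\in K_2(X'\times X')$.
\end{lemma}

\begin{proof}
Write the total tame symbol as $\sum_kD_k\otimes a_k$, where the $D_k$ are rational combinations of Hecke curves and the $a_k$ are multiplicatively independent. Weil reciprocity on a general very ample curve $C$ gives $\prod_ka_k^{D_k\cdot C}=1$. Thus each $D_k$ is numerically trivial. A multiple of it is therefore linearly equivalent to $p_1^*A_1+p_2^*A_2$, with $A_1,A_2$ of degree zero.

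Apply this correspondence to the canonical class $\mathfrak k$ of the second factor. The result is $\deg(\mathfrak k)A_1$. On the other hand, every Hecke curve sends $\mathfrak k$ to a multiple of $\mathfrak k$, since it is \'etale over both factors. As $\deg\mathfrak k>0$, comparing degrees shows that $A_1$ is torsion. The same holds for $A_2$. So each $D_k$ is the divisor of a Hecke unit, and the lemma follows.
\end{proof}

\subsection{The Weil representation}\label{sec:weil}
The quadratic space $(B,Q)$ is anisotropic, of signature $(2,2)$ and square discriminant. Let $(\cdot,\cdot)$ be its bilinear form. Let $L=m\OO$ for some $m\ge1$, with dual lattice $L'$. We always take $K$ so small that left and right multiplication by $K$ are trivial on $\widehat L'/\widehat L=L'/L$.

For $x=(x_1,\dots,x_n)\in B^n$ let $Q(x)$ be the matrix $\frac12((x_j,x_k))$. Let $\mathcal S_n$ be the space of functions on $(L'/L)^n$. The Weil representation $\rho$ of $\Sp_{2n}(\Z)$ on $\mathcal S_n$ is given by
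\begin{gather*}
\rho\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)\varphi(x)=e(-\tr bQ(x))\varphi(x),\qquad
\rho\left(\begin{smallmatrix}a&0\\0&a^{-t}\end{smallmatrix}\right)\varphi(x)=\varphi(xa),\\
\rho\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)\varphi(x)=|L'/L|^{-n/2}\sum_{x'}e\Big(\sum_j(x_j,x_j')\Big)\varphi(x').
\end{gather*}
It commutes with conjugation by $K_0$ on $L'/L$. For $\delta=\left(\begin{smallmatrix}\delta_1&\delta_2\\\delta_3&\delta_4\end{smallmatrix}\right)$ and $Z$ in the Siegel upper half--space $\HH_n$, put $J=\delta_3Z+\delta_4$. A function $F\colon\HH_n\to\mathcal S_n$ has \emph{weight} $k$ if it is fixed by all the operators
\[
(F|_k\delta)(Z)\coloneqq\det(J)^{-k}\rho(\delta)^{-1}F(\delta Z).
\]
We write $F_x$ for its components.

For $n=2$, the holomorphic forms of a given weight have a basis with rational Fourier coefficients. Indeed, let $\sigma\in\operatorname{Aut}(\C)$ have cyclotomic character $t$, and let $\delta_\sigma\equiv\left(\begin{smallmatrix}\delta_1&t\delta_2\\t^{-1}\delta_3&\delta_4\end{smallmatrix}\right)$ modulo the level. Scalar forms satisfy $(h|\delta)^\sigma=h^\sigma|\delta_\sigma$ by \cite{Sh2}. Moreover $\rho(\delta)^\sigma=\rho(\delta_\sigma)$, since $\sigma$ only rescales the additive character by $t$. So the space is stable under $\operatorname{Aut}(\C)$. The same holds after twisting $\rho$ by the non--trivial character of $\Sp_4(\Z)$, which has level two.

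\subsection{Theta functions and Borcherds products}
For $x=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in M_2(\R)$ and $z,w\in\HH$, with $y=\im z$, define
\[
\alpha(x)\coloneqq\frac{\bar z(cw+d)-(aw+b)}{2\sqrt{y\im w}},\qquad
\beta(x)\coloneqq\frac{z(cw+d)-(aw+b)}{2\sqrt{y\im w}}.
\]
Direct calculation gives
\begin{equation}\label{eq:ab}
Q(x)=|\alpha(x)|^2-|\beta(x)|^2,\qquad
y\frac{\partial}{\partial\bar z}\Big(\overline{\beta(x)}\beta(x')\Big)=-\frac i2\,\overline{\alpha(x)}\beta(x'),
\end{equation}
and, in terms of the hyperbolic distance,
\begin{equation}\label{eq:dist}
|\beta(x)|^2=Q(x)\sinh^2\big(\tfrac12\operatorname{dist}(z,xw)\big)\qquad\text{if }Q(x)>0.
\end{equation}
The products $\overline{\beta(x)}\beta(x')$ are invariant under the simultaneous action of $\SL_2(\R)^2$ on $x,x'$ and $(z,w)$. The Siegel theta function
\[
\theta(\tau;\varphi)\coloneqq v\sum_{x\in L'}\varphi(x)q^{Q(x)}e^{-4\pi v|\beta(x)|^2}\qquad(\varphi\in\mathcal S_1)
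\]
is thus a function of $(z,w)\in X'\times X'$. For a weakly holomorphic form $f\colon\HH\to\mathcal S_1$ of weight zero and $x\in L'$, let $c_f(x)$ be the coefficient of $q^{-Q(x)}$ in $f_x$. Let $\mathcal F$ be the standard fundamental domain for $\SL_2(\Z)$.

\begin{theorem}[Borcherds {\cite[Theorem 13.3]{Bo1}, \cite{Bo2}}]\label{thm:bor}
Suppose that $f$ has rational coefficients and $c_f(0)=0$. There is a Hecke unit $\Psi(f)$ whose divisor pulls back to $\frac12\sum_{Q(x)>0}c_f(x)C_x$ on $\HH^2$. Off the curves $C_x$ with $c_f(x)\ne0$, and up to an additive constant,
\[
-4\log|\Psi(f)|=\lim_{T\to\infty}\int_{\mathcal F\cap\{v\le T\}}\theta(\tau;f(\tau))\,d\mu(\tau).
\]
\end{theorem}

\subsection{Humbert surfaces}\label{sec:humbert}
Write $Z=U+iY=\left(\begin{smallmatrix}\tau_1&\zeta\\\zeta&\tau_2\end{smallmatrix}\right)\in\HH_2$ with $\tau_j=u_j+iv_j$, and let $\Gamma_2=\Sp_4(\Z)$. We call $Y$ \emph{reduced} if $0\le2Y_{12}\le v_2\le v_1$. Siegel's fundamental domain $\mathcal F_2$ consists of those $Z$ with $|U_{jk}|\le\frac12$ and $Y$ reduced for which $\det Y$ is maximal in the orbit. For large $v_1$ the last condition is equivalent to $|\tau_2|\ge1$ \cite{Go}.

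Let $H_1\coloneqq\{\zeta=0\}$. Igusa's cusp form $\chi_5$ \cite{Ig} has weight five, a quadratic character, and rational coefficients. It vanishes simply along the translates of $H_1$, which are disjoint, and nowhere else. We normalise it by $\chi_5=2\pi i\zeta\,\eta(\tau_1)^{12}\eta(\tau_2)^{12}+O(\zeta^3)$.

Let $E$ be a real quadratic field with discriminant $\Delta$, different $\mathfrak d$, real embeddings $\sigma_1,\sigma_2$, and integral basis $o_1,o_2$. Put $A=(\sigma_k(o_j))_{j,k}$, ordered so that $\det A=\sqrt\Delta$, and define
\[
Z'\coloneqq A^{-1}ZA^{-t},\qquad\ell(Z)\coloneqq\Delta Z_{12}',\qquad H\coloneqq\{\ell=0\}.
\]
We recall some facts from \cite[Chapter IX]{vdG}. We have $\ell(Z)=\tr(T_0Z)$ for a primitive half--integral matrix $T_0$ of discriminant $\Delta$. Through the coordinates $Z'$, the group
\[
\Gamma_E\coloneqq\left\{\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL_2(E):a,d\in\OO_E,\ b\in\mathfrak d^{-1},\ c\in\mathfrak d\right\}
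\]
embeds in $\Gamma_2$. It acts on $H\cong\HH^2$ in the usual way and satisfies $\ell(\delta Z)=\det(J)^{-1}\ell(Z)$. The stabiliser of $H$ is generated by $\Gamma_E$ and the element of $\GL_2(\Z)$ given by conjugation on $\OO_E$. The translates of $H_1$ and of $H$ are exactly the divisors
\begin{equation}\label{eq:humbert}
a\tau_1+b\zeta+c\tau_2+d\det Z+e=0\qquad(a,b,c,d,e\in\Z)
\end{equation}
with $b^2-4ac+4de$ equal to $1$ and $\Delta$, respectively. There is a scalar modular form $\Pi_\Delta$ for $\Gamma_2$, possibly with character, which has rational coefficients and whose divisor is the sum of the translates of $H$. It is the Borcherds product \cite{Bo1} of the form $q^{-\Delta}+O(1)$ of weight $-\frac12$ in the plus space.

\begin{lemma}\label{lem:humbert}
Suppose that $Z$ lies on a divisor \eqref{eq:humbert} and that $\det Y>\Delta/4$. Then $d=0$ and $av_1+bY_{12}+cv_2=0$. Only finitely many triples $(a,b,c)$ occur for reduced $Y$. If also $\det Y>\Delta v_2^2/4$, then the divisor is a component of $\{\zeta\in\Z\tau_2+\Z\}$.
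\end{lemma}

\begin{proof}
If $d\neq0$, the equation reads $\det(Z+R)=-(b^2-4ac+4de)/(4d^2)$ with $R$ real and symmetric. This is impossible because $|\det(Z+R)|\ge\det Y$. So $d=0$. The imaginary part of \eqref{eq:humbert} then says that $t=(Y_{12}+i\sqrt{\det Y})/v_2$ lies on the geodesic $a|t|^2+b\re t+c=0$. For $a\ne0$ this is a semicircle of radius at most $\sqrt\Delta/(2|a|)$. For $a=0$ we have $b=\pm1$, since $\Delta$ is not a square. If $Y$ is reduced, then $t\in\mathcal F$. Both remaining claims follow.
\end{proof}

\section{Meromorphic Siegel modular forms and Steinberg symbols}\label{sec:symbols}

From now on $E$ is a real quadratic subfield of $B$. We regard $B$ as a right $E$--vector space, so that $B\otimes E=\operatorname{End}_E(B)$. Fix an $\OO_E$--lattice $\Lambda\subset B$ and put $M\coloneqq\operatorname{End}_{\OO_E}(\Lambda)$. This is an even unimodular $\OO_E$--lattice for $Q$. Choose $L$ so that $L\otimes\OO_E\subset M$. Then $M\subset L'\otimes\OO_E$, and $K$ stabilises $\Lambda$.

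Identifying $(x_1,x_2)\in B^2$ with $x_1\otimes o_1+x_2\otimes o_2$, we view the characteristic function $\one_M$ as an element of $\mathcal S_2$. It is fixed by $\Gamma_E$. Indeed, $\one_M$ is fixed by the upper unipotent elements of $\Gamma_E$, because $Q(M)\subset\OO_E$. It is fixed by the lower ones, because its Fourier transform is supported on $\mathfrak d^{-1}M$. These elements generate every congruence quotient of $\Gamma_E$. Hence
\[
\mathcal P\coloneqq\sum_{\delta\in\Gamma_E\backslash\Gamma_2}\frac{\one_M}{2\pi i\,\ell}\Big|_1\delta
\]
is a well--defined principal part: near a given point we keep only the finitely many terms which have a pole there. Its residue along $H$ is $r/(2\pi i)$ for a constant $r\in\mathcal S_2$. The description of the stabiliser of $H$ shows that $r$ takes rational values.

\begin{proposition}\label{prop:F}
There is a meromorphic function $F\colon\HH_2\to\mathcal S_2$ of weight one such that $\chi_5\cdot(F-\mathcal P)$ is locally holomorphic and
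\[
G(\tau_1,\tau_2)\coloneqq\lim_{\zeta\to0}2\pi i\zeta F(Z)=\sum_jf_j(\tau_1)\otimes f_j'(\tau_2),
\]
where the sum is finite and $f_j,f_j'$ are weakly holomorphic forms of weight zero with rational coefficients.
\end{proposition}

\begin{proof}
Let $k$ be a smooth function of the distance to $H$ which equals $1$ near $H$ and vanishes at distance at least $1$. The locally finite sum
\[
h_0\coloneqq\chi_5\sum_{\delta\in\Gamma_E\backslash\Gamma_2}\frac{k\one_M}{2\pi i\,\ell}\Big|_1\delta
\]
has weight six, with the character of $\chi_5$, and $h_0-\chi_5\mathcal P$ is locally smooth. So $\db h_0$, taken off the poles, extends to a smooth closed $(0,1)$--form $\lambda$. The invariant norm of $\db k/\ell$ is bounded, since $\SL_2(\R)^2$ acts cocompactly on its support. At $Z\in\mathcal F_2$ the number of non--zero terms is bounded by a power of $\tr Y$, because the coefficients in \eqref{eq:humbert} are. As $\chi_5$ decays exponentially in $\tr Y$, the form $\lambda$ is square--integrable.

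Pass to a torsion--free normal subgroup of finite index on which $\rho$ and the character are trivial. The quotient is a complete K\"ahler manifold. The bundle of weight six is its canonical bundle tensored with the bundle of weight three, whose curvature is a positive multiple of the K\"ahler form. By the $L^2$ existence theorem \cite[Chapter VIII, Theorem 6.1]{De} we have $\lambda=\db h_1$ with $h_1$ smooth. After averaging, $h_1$ transforms like $h_0$ under $\Gamma_2$. Then $F=(h_0-h_1)/\chi_5$ has the required poles.

Next we arrange rationality. The admissible $F$ are precisely the quotients $h/(\chi_5\Pi_\Delta)$, where $h$ is a holomorphic form of the appropriate weight and character with
\[
h|_H=r\cdot\Big(\chi_5\frac{\Pi_\Delta}{2\pi i\,\ell}\Big)\Big|_H.
\]
Group the Fourier indices into classes $T+\Q T_0$, each of which contains finitely many semi--positive indices. Restriction to $H$ replaces the coefficients $a(T+nT_0)$ by their sum. Division of $\Pi_\Delta$ by $2\pi i\ell$, followed by restriction, replaces them by $\sum_nn\,a(T+nT_0)$. So the condition is a system of linear equations with rational coefficients. By Section \ref{sec:weil} it has a solution $h$ with rational Fourier coefficients, which we now use.

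The function $G$ is holomorphic on $\HH^2$, since it is also the residue of $F-\mathcal P$. It has weight zero in each variable. By Lemma \ref{lem:humbert}, $\chi_5F$ is holomorphic when $(\zeta,\tau_2)$ lies in a compact set and $v_1$ is large. Its coefficient $\phi(\zeta)$ at $e(-t\tau_1)$ is therefore entire in $\zeta$, and $\|\phi(\zeta)\|e^{2\pi t(\im\zeta)^2/v_2}$ is periodic under $\Z\tau_2+\Z$. For $t>0$, Liouville's theorem gives $\phi=0$. Thus $(\chi_5F)|_{H_1}=\eta(\tau_1)^{12}\eta(\tau_2)^{12}G$ is holomorphic at the cusp in $\tau_1$, and by symmetry in $\tau_2$. It therefore lies in the tensor square of a finite--dimensional space of modular forms. Its product with the non--zero rational series $\Pi_\Delta|_{H_1}$ is $h|_{H_1}$, so its coefficients are rational. This gives the stated decomposition.
\end{proof}

We fix such an $F$ and take the $f_j$, and likewise the $f_j'$, linearly independent. For $x,x'\in L'$ put
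\[
c(x,x')\coloneqq\sum_jc_{f_j}(x)c_{f_j'}(x').
\]
The matrix $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ has determinant $-1$ and $F$ has odd weight. Hence $G$ changes sign when its two factors are exchanged, and $c(x',x)=-c(x,x')$.

\begin{proposition}\label{prop:rel}
We have $c_{f_j}(0)=c_{f_j'}(0)=0$ for all $j$. If $x,x'\in L'$ and $Q(x)>0$, then
\[
\sum_{n\in\Z}c(x,x'+nx)=0.
\]
\end{proposition}

\begin{proof}
Let $t=Q(x)$, fix $\tau_2$, and let $\phi_{x'}(\zeta)$ be the coefficient of $e(-t\tau_1)$ in $F_{(x,x')}$ for large $v_1$. By Lemma \ref{lem:humbert} it is meromorphic on $\C$, with at most simple poles at $\Z\tau_2+\Z$ and no others. The transformation law of $F$ gives
\[
\phi_{x'}(\zeta+1)=e(-(x,x'))\phi_{x'}(\zeta),\qquad
\phi_{x'}(\zeta+\tau_2)=e(2t\zeta+t\tau_2)\phi_{x'+x}(\zeta).
\]
For $x=0$ the function $\phi_{x'}$ is elliptic, so its residue at $0$ vanishes. This says that $\sum_jc_{f_j}(0)f_j'=0$. Linear independence and antisymmetry give the first claim.

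For $t>0$ put $x_n=x'+nx$. The convergent series
\[
\sum_{n\in\Z}\phi_{x_n}(\zeta)\,e\big((x,x_n)\zeta+Q(x_n)\tau_2\big)
\]
is elliptic. The vanishing of its residue at $0$ reads
\[
\sum_n\sum_jc_{f_j}(x)f_{j,x_n}'(\tau_2)\,e(Q(x_n)\tau_2)=0.
\]
The constant term of this identity is the second claim.
\end{proof}

\begin{theorem}\label{thm:class}
There are $a_k\in\Qb^\times$ and Hecke units $U_k$ such that
\[
\xi_\Lambda\coloneqq\sum_j\{\Psi(f_j'),\Psi(f_j)\}+\sum_k\{a_k,U_k\}\in K_2(X'\times X').
\]
\end{theorem}

\begin{proof}
By Lemma \ref{lem:constants} it is enough to show that the tame symbol of the first sum along each $C_b$ has no zeros or poles. The order of $\Psi(f)$ along $C_b$ is $\frac12\sum_xc_f(x)$, where $x$ runs over the non--zero vectors of $L'\cap\Q b$. By antisymmetry, the tame symbol is the restriction to $C_b$ of a function with divisor
\[
\pm\frac12\sum_x\sum_{x'\in L'\setminus\Q b}c(x,x')\,C_{x'},
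\]
where $C_{x'}$ is empty if $Q(x')<0$. The sum is locally finite. In all cases $C_{x'}$ is the divisor of the numerator of $\beta(x')$. This numerator is linear in $x'$, and it vanishes identically on $C_b$ for $x'\in\Q b$. So the divisor $C_{x'}|_{C_b}$ depends only on the coset $x'+\Z x$. By Proposition \ref{prop:rel}, each coset contributes zero.
\end{proof}

\section{Evaluation of the regulator}\label{sec:reg}

Fix a holomorphic differential $\omega$ on $X'$. The fibres $X'\times\{w\}$ are homotopic, so
\[
R_\Lambda(\omega)\coloneqq\int_{X'}\reg\big(\xi_\Lambda|_{X'\times\{w\}}\big)\wedge\omega
\]
does not depend on $w\in X'(\C)$. No fibre is a Hecke curve, so $\xi_\Lambda$ is restricted by restricting the functions in its symbols. In this section $\doteq$ denotes equality up to a non--zero rational factor which depends only on $E$ and the covolume of $\Lambda$ in $M_2(\R)$. That covolume is rational, because $\OO$ has covolume $DN$.

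From now on $\db$ acts in $z$. For a $(0,1)$--form $\Omega$ in $z$ which depends on $w$, put
\[
\langle\Omega\rangle\coloneqq\int_{w\in X'}\Big(\int_{z\in X'}\Omega\wedge\omega\Big)d\nu(w),
\]
where $\nu$ is the hyperbolic probability measure. Note that $\langle\db h\rangle=0$ for functions $h$.

For $x=(x_1,x_2)\in M_2(\R)^2$ let $\alpha,\beta$ be the columns with entries $\alpha_j=\alpha(x_j)$ and $\beta_j=\beta(x_j)$. With $\varepsilon=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ and $\operatorname{Sym}(R)=\frac12(R+R^t)$, define
\[
\g(x,Z)\coloneqq e(\tr Q(x)Z)\,e^{-4\pi\bar\beta^tY\beta},\qquad
W(x,Z)\coloneqq\det(Y)^2\operatorname{Sym}\big(Y\bar\alpha(\varepsilon\beta)^t\big)\,\g(x,Z).
\]
Let $\db_{jk}=\frac12(1+\delta_{jk})\,\partial/\partial\bar Z_{jk}$. To $\varphi\in\mathcal S_2$ we attach the vector field on $\HH_2$
\[
\mathcal V(\varphi)\coloneqq\sum_{j,k}\Big\langle\sum_{x\in(L')^2}\varphi(x)W_{jk}(x,Z)\frac{d\bar z}y\Big\rangle\,\db_{jk}.
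\]

\begin{lemma}\label{lem:field}
The field $\mathcal V(\varphi)$ is divergence--free for the invariant measure $\det(Y)^{-3}dU\,dY$. The field $\Xi$ whose value at $Z$ is that of $\mathcal V(F(Z))$ is $\Gamma_2$--invariant.
\end{lemma}

\begin{proof}
On functions of $Y$ the operator $\db_{jk}$ equals $\frac i2\partial_{jk}$, where $\partial_{jk}=\frac12(1+\delta_{jk})\,\partial/\partial Y_{jk}$. We have
\[
\sum_j\partial_{jk}Y_{jl}=\tfrac32\delta_{kl},\qquad\partial_{jk}\det Y=\det(Y)(Y^{-1})_{jk},\qquad\partial_{jk}(\bar\beta^tY\beta)=\re(\bar\beta_j\beta_k).
\]
Using $\beta^t\varepsilon\beta=0$ and then \eqref{eq:ab}, we find
\begin{align*}
\det(Y)^3\sum_{j,k}\db_{jk}\frac{W_{jk}}{\det(Y)^3}
&=\frac i2\det(Y)^2\Big(\big(\tfrac32-1\big)\bar\alpha^t\varepsilon\beta-2\pi(\bar\alpha^tY\beta)(\bar\beta^t\varepsilon\beta)\Big)\g\\
&=-\frac12\det(Y)^2\,y\frac\partial{\partial\bar z}\big((\bar\beta^t\varepsilon\beta)\g\big).
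\end{align*}
After summation over $x$ this is killed by $\langle\,\cdot\,d\bar z/y\rangle$, which proves the first claim.

The entries of $\bar\alpha\beta^t$ are linear on the positive plane and on the negative plane attached to $(z,w)$, so they are harmonic. By Poisson summation, $\vartheta(Z;\varphi)=\sum_x\varphi(x)\bar\alpha\beta^t\g(x,Z)$ obeys the usual law
\[
\vartheta(\delta Z;\rho(\delta)\varphi)=|\det J|^2\,J\,\vartheta(Z;\varphi)\,\bar J^t.
\]
Also $\im(\delta Z)=\bar J^{-t}YJ^{-1}$ and $\bar J^t\varepsilon^t=\det(\bar J)\varepsilon^t\bar J^{-1}$. Hence $\sum_x\varphi(x)W(x,Z)$ transforms by $R\mapsto\det(J)^{-1}\bar J^{-t}R\bar J^{-1}$. This is the law of an antiholomorphic tangent vector, multiplied by $\det(J)^{-1}$. The weight of $F$ cancels that factor.
\end{proof}

For $x\in M$ we have $xA=(\sigma_1x,\sigma_2x)$. Define the Hilbert theta function
\[
\theta_M(\tau_1,\tau_2)\coloneqq v_1v_2\sum_{x\in M}\prod_{j=1}^2e\big(Q(\sigma_jx)\tau_j\big)e^{-4\pi v_j|\beta(\sigma_jx)|^2}.
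\]
In sums of products of this shape, $\db_j$ denotes $\db$ applied to the $j$--th factor only. The function $\Theta_M\coloneqq\langle\db_1\theta_M\rangle$ is $\Gamma_E$--invariant. It decreases rapidly at every cusp, because its expansion there is a theta series in which the term $x=0$ vanishes.

\begin{proposition}\label{prop:stokes}
We have
\[
iR_\Lambda(\omega)\doteq\sqrt\Delta\int_{\Gamma_E\backslash\HH^2}\Theta_M\,d\mu(\tau_1)\,d\mu(\tau_2).
\]
\end{proposition}

\begin{proof}
\emph{The divergence of $\Xi$.} Locally $F$ is a sum of functions with one simple pole each, so $\Xi$ is locally integrable. By Lemma \ref{lem:field} and the formula $\partial_{\bar\zeta}(1/\zeta)=\pi\delta_0$, its divergence is a measure on the polar divisor. On $H_1$, \eqref{eq:ab} gives
\[
\sum_x\varphi(x_1)\varphi'(x_2)W_{12}(x,Z)\frac{d\bar z}y=-\frac{v_1v_2}{4\pi i}(\db_1-\db_2)\big(\theta(\tau_1;\varphi)\theta(\tau_2;\varphi')\big).
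\]
Under $\langle\cdot\rangle$ we may replace $\db_1-\db_2$ by $2\db_1$. So the pole along $H_1$ contributes the measure
\[
c_0\,\Theta_1\,d\mu(\tau_1)\,d\mu(\tau_2),\qquad
\Theta_1\coloneqq\sum_j\big\langle\theta(\tau_2;f_j'(\tau_2))\,\db\theta(\tau_1;f_j(\tau_1))\big\rangle,
\]
with an absolute constant $c_0\ne0$. Moreover $W(x,AZ'A^t)=\Delta^{3/2}A\,W(xA,Z')A^t$ and $\ell=\Delta Z_{12}'$. The same computation in the coordinates $Z'$ shows that the term $\one_M/(2\pi i\ell)$ of $\mathcal P$ contributes $c_0\sqrt\Delta\,\Theta_M\,d\mu\,d\mu$ along $H$.

Let $\kappa$ be a smooth function which equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. Put $\kappa_T(Z)=\kappa(T^{-1}\max_\delta\det\im\delta Z)$. This is a Lipschitz function with compact support on $\Gamma_2\backslash\HH_2$. Integrating it against the divergence and unfolding, we obtain
\begin{equation}\label{eq:stokes}
c_1\int_{\mathcal F^2}\kappa_T\Theta_1\,d\mu\,d\mu+c_2\sqrt\Delta\int_{\Gamma_E\backslash\HH^2}\kappa_T\Theta_M\,d\mu\,d\mu=-\frac1{c_0}\int_{\mathcal F_2}\Xi(\kappa_T)\frac{dU\,dY}{\det(Y)^3}.
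\end{equation}
Here $c_1,c_2$ are positive rational numbers coming from finite stabilisers. The second integral tends to the integral in the proposition as $T\to\infty$.

\emph{The right--hand side of \eqref{eq:stokes} tends to zero.} Its integrand is supported on $T\le\det Y\le2T$. We have $\tr(WY^{-1})=\det(Y)^2(\bar\alpha^t\varepsilon\beta)\g$. So the integrand is a bounded function of $\det Y$ times
\begin{equation}\label{eq:bdry}
\frac1{\det Y}\Big\langle\sum_x(\bar\alpha^t\varepsilon\beta)\,F_x(Z)\,e(\tr Q(x)Z)\,e^{-4\pi\bar\beta^tY\beta}\frac{d\bar z}y\Big\rangle\,dU\,dY.
\end{equation}
The terms with $x_1=0$ vanish. The function $F_x(Z)e(\tr Q(x)Z)$ has period one in each entry of $U$. We bound its mean value in two regions, separated by a large constant $C$.

Suppose that $v_2\ge C$. The finitely many walls in Lemma \ref{lem:humbert} divide the cone of reduced matrices into convex chambers. The form $F$ is holomorphic on the tube over the part of each open chamber where $\det Y>\Delta/4$. Fix a point $Y_0$ in that part. By Cauchy's theorem the mean over $U$ does not depend on $Y$, so it is $O(e^{-2\pi\tr Q(x)Y_0})$. We take $C$ so large that $Y\ge2Y_0$ for every chamber.

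Suppose that $v_2\le C$. Then $(\zeta,\tau_2)$ stays in a compact set. By Lemma \ref{lem:humbert}, $\zeta F$ is holomorphic for $v_1\ge v_0$, where $v_0$ is a large constant. Let $Y_0$ be $Y$ with $v_1$ replaced by $v_0$. The mean over $u_1$ does not depend on $v_1$, so it is $O(|\zeta|^{-1}e^{-2\pi\tr Q(x)Y_0})$. The factor $|\zeta|^{-1}$ is integrable, and $v_1\ge2v_0$ for large $T$.

Now $\tr Q(x)Y_0=\bar\alpha^tY_0\alpha-\bar\beta^tY_0\beta$. In both regions there is therefore a constant $c>0$ with
\[
|\bar\alpha^t\varepsilon\beta|\,e^{-2\pi\tr Q(x)Y_0-4\pi\bar\beta^tY\beta}\ll v_2^{-1/2}\,e^{-c(\|\alpha\|^2+\|\beta\|^2)}\,e^{-cv_1|\beta_1|^2}.
\]
Let $(z,w)$ range over a compact fundamental set. The suprema of the middle factor have a finite sum over $x$. Since $B$ is a division algebra, $|Q(x_1)|$ is bounded below for $0\ne x_1\in L'$. By \eqref{eq:ab} and \eqref{eq:dist}, the integral of the last factor is $O(1/v_1)$, uniformly in $x_1$. Hence the region $v_2\le C$ contributes $O(1/T)$. In the region $v_2\ge C$ we have $v_1\asymp T/v_2$, $v_2\ll\sqrt T$, and $0\le Y_{12}\le v_2$, so it contributes
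\[
\ll\frac1T\int_{v_2\ll\sqrt T}v_2^{1/2}\,dv_2\ll T^{-1/4}.
\]

\emph{The first term of \eqref{eq:stokes}.} On $\mathcal F^2$ the function $\kappa_T$ does not depend on $u_j$ once $v_j\ge C$. In that range we may replace each $\theta(\tau;f(\tau))$ by its mean over $u$, which is
\[
v\sum_{x\neq0}c_f(x)e^{-4\pi v|\beta(x)|^2}.
\]
Here we used $c_f(0)=0$. On a compact set of $(z,w)$, this sum and its derivative are exponentially small in $v$, apart from finitely many terms with $Q(x)>0$. By \eqref{eq:dist}, its norm in $L^3(X'\times X')$ is $O(v^{2/3})$, and the norm of its derivative in $L^{3/2}$ is $O(v^{5/6})$. Both bounds are integrable against $dv/v^2$. H\"older's inequality now justifies passing to the limit and interchanging the integrals. By Theorem \ref{thm:bor} and \eqref{eq:reg},
\[
\lim_{T\to\infty}\int_{\mathcal F^2}\kappa_T\Theta_1\,d\mu\,d\mu=16\sum_j\big\langle\log|\Psi(f_j')|\;\db\log|\Psi(f_j)|\big\rangle=-8iR_\Lambda(\omega).\qedhere
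\]
\end{proof}

It remains to integrate $\Theta_M$. Choose columns $e_1,e_2\in\R^2$ with $\det(e_1,e_2)=1$ on which $E\subset M_2(\R)$ acts by $\sigma_1,\sigma_2$. Let $\mathfrak c\subset\HH$ be the geodesic from $\R e_2$ to $\R e_1$, and let $E^+=E^\times\cap B^+$. For $b\in B^+$ let $\mathfrak c_b$ be the closed geodesic $(\Gamma'\cap bE^\times b^{-1})\backslash b\mathfrak c$. We give the finite idele group $E_f^\times$ the Haar measure for which $\widehat\OO_E^\times$ has volume one. For a left $\Gamma'$--invariant Schwartz function $\varphi$ on $B_f$ and $\re s>2$ put
\[
\mathcal Z_{\Gamma'}(\varphi,s)\coloneqq\sum_{b\in\Gamma'\backslash B^+/E^+}\Big(\int_{E_f^\times}\varphi(bt)|Q(bt)|_f^s\,dt\Big)\int_{\mathfrak c_b}\omega.
\]
We write $\one_\Lambda$ for the characteristic function of $\widehat\Lambda\subset B_f$.

\begin{theorem}\label{thm:reg}
The function $\mathcal Z_{\Gamma'}(\one_\Lambda,s)$ extends holomorphically to $s=2$, and
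\[
R_\Lambda(\omega)\doteq\frac1\pi\,\mathcal Z_{\Gamma'}(\one_\Lambda,2).
\]
\end{theorem}

\begin{proof}
We use the following standard facts (see \cite[Chapter II]{Ef} and \cite[Chapter IV]{vdG}), in which $R_E$ is the regulator of $E$. The weight zero Eisenstein series attached to a cusp of a Hilbert modular group converges for $\re s>1$. It has a simple pole at $s=1$ with constant residue. For the series $\mathcal E(\tau,s)$ of $\Gamma_E$ obtained by averaging $(v_1v_2)^s$, the residue is $2R_E\Delta^{-1/2}/\operatorname{vol}(\Gamma_E\backslash\HH^2)$. The volume lies in $\Q^\times\pi^2$, and $\zeta_E(2)\in\Q^\times\pi^4\sqrt\Delta$.

Unfold $\Theta_M$ against $\mathcal E$. The torus $\R^2/\mathfrak d^{-1}$ has volume $\Delta^{-1/2}$, and integration over it selects the $x\in M$ with $Q(x)=0$. For $\re s>1$ we get
\begin{equation}\label{eq:RS}
\int\Theta_M\,\mathcal E(\tau,s)\,d\mu\,d\mu=\frac{2\Gamma(s)^2}{\sqrt\Delta\,(4\pi)^{2s}}\Big\langle\db_1\sum_{\substack{x\in(M\setminus0)/\OO_E^\times\\Q(x)=0}}\ \prod_{j=1}^2|\beta(\sigma_jx)|^{-2s}\Big\rangle.
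\end{equation}
These $x$ are the endomorphisms of $\Lambda$ of rank one. Their images span lines $bE$ with $b\in B^+/E^+$. Put $\mathfrak a_b=\{a\in E:ba\in\Lambda\}$ and $\Lambda^\vee=\operatorname{Hom}_{\OO_E}(\Lambda,\OO_E)$. The $x$ belonging to $bE$ are the maps $b\otimes l$ with $0\ne l\in\mathfrak a_b\Lambda^\vee$. Then $\sigma_jx$ is the product of the column $p_j=be_j$ and a row $l_j\in\R^2$, and
\[
|\beta(\sigma_jx)|^{-2}=4\cdot\frac y{|p_{j,2}z-p_{j,1}|^2}\cdot\frac{\im w}{|l_{j,1}w+l_{j,2}|^2}.
\]

Consider first the sum over $l$. After multiplication by $\mathrm N(\mathfrak a_b)^{2s}$, the series
\[
\sum_{l\in(\mathfrak a_b\Lambda^\vee\setminus0)/\OO_E^\times}\ \prod_j\Big(\frac{\im w}{|l_{j,1}w+l_{j,2}|^2}\Big)^s
\]
depends only on the ideal class of $\mathfrak a_b$. It is a combination of Eisenstein series. Counting lattice points in $\R^4$ shows that its residue at $s=1$, with this normalisation, is
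\[
\pi^2R_E/\covol(\Lambda^\vee)=\pi^2R_E\Delta^{-2}\covol(\Lambda),
\]
whatever the class and the point $w$. The remaining sum is
\[
I(s)\coloneqq\int_{X'}\sum_{b\in B^+/E^+}\mathrm N(\mathfrak a_b)^{-2s}\,\db_1\prod_j\Big(\frac y{|p_{j,2}z-p_{j,1}|^2}\Big)^s\wedge\omega.
\]
The part of the integrand belonging to one ideal class is a derivative of the Eisenstein series at a cusp of $\SL(\Lambda)$. It is holomorphic at $s=1$, because the residue of that series is constant. Taking residues in \eqref{eq:RS} thus gives $\int\Theta_M\,d\mu\,d\mu\doteq\pi^2I(1)$. By Proposition \ref{prop:stokes},
\begin{equation}\label{eq:RI}
iR_\Lambda(\omega)\doteq\pi^{-2}\zeta_E(2)I(1).
\end{equation}

Finally we unfold $I(s)$ along the orbits of $\Gamma'$. In the term of $b$, substitute $z\mapsto b(e_1,e_2)z$. The term becomes $(\mathrm N(\mathfrak a_b)Q(b))^{-2s}$ times the integral of $\db(y^s)(y/|z|^2)^s\wedge\omega$ over a half--annulus about $0$. By Cauchy's theorem the integral of $\omega$ along each radial segment is $\int_{\mathfrak c_b}\omega$. In polar coordinates the integral is therefore
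\[
-s\int_0^\pi e^{-i\phi}\sin^{2s-1}\phi\,d\phi\int_{\mathfrak c_b}\omega=is\int_0^\pi\sin^{2s}\phi\,d\phi\int_{\mathfrak c_b}\omega.
\]
Moreover $\zeta_E(2s)(\mathrm N(\mathfrak a_b)Q(b))^{-2s}=\int\one_\Lambda(bt)|Q(bt)|_f^{2s}\,dt$. Hence
\[
\zeta_E(2s)I(s)=is\int_0^\pi\sin^{2s}\phi\,d\phi\cdot\mathcal Z_{\Gamma'}(\one_\Lambda,2s).
\]
At $s=1$ the factor in front of $\mathcal Z_{\Gamma'}$ is $i\pi/2$. Together with \eqref{eq:RI} this proves the theorem.
\end{proof}

\section{The general regulator formula and the proof of Theorem \ref{thm:intro}}\label{sec:main}

We regard $\psi$ as a character of $\mathbb A_f^\times/\Q_{>0}\cong\widehat\Z^\times$. Let $\omega$ now be a holomorphic differential on $X$. By strong approximation, every $h\in B_f^\times$ has the form $b^{-1}k$ with $b\in B^+$ and $k\in K_0$. We put $\omega_h\coloneqq\psi(Q(h))\,b^*\omega$, which is a form on $\HH$. For a real quadratic field $E\subset B$, define $\gamma_E(h)\in H_1(X(\C),\Q)$ by
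\[
\int_{\gamma_E(h)}\omega=\int_{E^+\backslash(\mathfrak c\times E_f^\times)}\omega_{th}\,dt\qquad\text{for all }\omega.
\]
This class is a rational combination of closed geodesics. Let $\mathcal H_\psi$ be the $\Q$--span of the $\gamma_E(h)$, for all $E$ and $h$. For $p\nmid DNN_\psi$ we have
\begin{equation}\label{eq:hecke}
\sum_g\omega_{hg^{-1}}=\psi(p)^n(T_{p^n}\omega)_h,
\end{equation}
where $g$ runs over the classes in $\OO_p^\times\backslash\OO_p$ with $\operatorname{ord}_pQ(g)=n$. In particular $\mathcal H_\psi$ is stable under these $T_p$. On holomorphic differentials we define the operator
\[
\mathcal L_\psi\coloneqq\sum_{(n,DNN_\psi)=1}\psi(n)n^{-2}T_n.
\]

\begin{theorem}\label{thm:main}
Let $P$ be a closed point of $X$. For every $\gamma\in\mathcal H_\psi$ there is a class $\xi\in\mathcal B_P$ with $\sigma\xi=\psi(\sigma)\xi$ for all $\sigma\in\operatorname{Gal}(\Qb/\Q)$ such that
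\[
\int_{X(\C)}\reg(\xi)\wedge\omega=\frac1\pi\int_\gamma\mathcal L_\psi\omega
\]
for every holomorphic differential $\omega$ on $X$.
\end{theorem}

\begin{proof}
\emph{Construction of the class.} Fix $E$, $\Lambda$, and $F$ as in Section \ref{sec:symbols}, and take $K\subset\ker(\psi\circ Q)$. Let $S_K\subset X_K\times X_K$ be the union of the squares of the components of $X_K$. It is defined over $\Q$. For $g\in K_0$, the form with components $F_{g^{-1}xg}$ satisfies Proposition \ref{prop:F} for the lattice $g\Lambda$, which has the same covolume as $\Lambda$. We use this form on the component of $S_K$ given by $g$.

There the Borcherds product belonging to $f_j$ has divisor $\frac12\sum_bc_{f_j}(g^{-1}bg)C_b$, where $c_{f_j}(g^{-1}bg)$ is the coefficient of $q^{-Q(b)}$ in the component $g^{-1}bg$ of $f_j$. These divisors are the restrictions of a single rational combination of Hecke correspondences of $X_K$, so together they form a divisor over $\Q$. The same holds for $f_j'$. We may therefore scale the Borcherds products so that they are Galois--invariant functions on $S_K$. Theorem \ref{thm:class} supplies correction terms on each component, and we replace their sum by its Galois average. This gives a Galois--invariant class in $K_2(S_K)$ which has the form $\xi_{g\Lambda}$ on the component of $g$.

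For each point $w\in X_K(\Qb)$ over $P$, restrict this class to the fibre of the second projection over $w$. The sum of these restrictions is a Galois--invariant class on $X_K$. All its functions have their zeros and poles over the Hecke orbit of $P$. Multiply it by $\psi(Q(g))$ on the component of $g$, and take the norm to $X$. We obtain $\xi\in\mathcal B_P$ with $\sigma\xi=\psi(\sigma)\xi$.

\emph{Its regulator.} Every component contains the same number of points $w$, since $K_0$ permutes the components transitively over $X$. Put $\varphi=\int_{K_0}\psi(Q(g))\one_{g\Lambda}\,dg$, where $K_0$ has volume one. By Theorem \ref{thm:reg}, $\int\reg(\xi)\wedge\omega$ equals $\pi^{-1}\mathcal Z_{\Gamma'}(\varphi,2)$, up to a non--zero rational factor independent of $\omega$. As $\varphi$ is left $\Gamma$--invariant, we may replace $\Gamma'$ by $\Gamma$. For $\re s>2$,
\begin{align*}
\tfrac12\mathcal Z_\Gamma(\varphi,s)&=\int_{E^+\backslash(\mathfrak c\times E_f^\times)}\sum_{b\in\Gamma\backslash B^+}\varphi(bt)|Q(bt)|_f^s\,b^*\omega\,dt\\
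&=\int_{B_f^\times}\one_\Lambda(g)|Q(g)|_f^s\Big(\int_{\gamma_E(g^{-1})}\omega\Big)dg.
\end{align*}
For the second equality, note that $b\mapsto g=bt$ is a bijection from $\Gamma\backslash B^+$ to $K_0\backslash B_f^\times$, and that $b^*\omega=\omega_{tg^{-1}}$. Moreover, both $\varphi(g)$ and $\omega_{tg^{-1}}$ transform by $\psi\circ Q$ when $g$ is multiplied by $K_0$ on the left.

Every $\Q$--valued Schwartz function $\varphi'$ on $B_f$ which is right $\widehat\OO_E^\times$--invariant is a rational combination of functions $\one_\Lambda$. Indeed, at a prime $\mathfrak p$ of $E$, for a lattice $\Lambda_0$ and a vector $x\notin\Lambda_0$, we have
\[
x\OO_{E,\mathfrak p}^\times+\Lambda_0=(x\OO_{E,\mathfrak p}+\Lambda_0)\setminus(x\mathfrak p+\Lambda_0).
\]
By linearity, each such $\varphi'$ gives a class $\xi\in\mathcal B_P$ in the $\psi$--eigenspace with
\begin{equation}\label{eq:GJ}
\int\reg(\xi)\wedge\omega=\frac1\pi\lim_{s\to2^+}\int_{B_f^\times}\varphi'(g)|Q(g)|_f^s\Big(\int_{\gamma_E(g^{-1})}\omega\Big)dg.
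\end{equation}

\emph{The choice of $\varphi'$.} Let $\Sigma$ be a finite set of primes which contains those dividing $DNN_\psi$ and those with $\OO_E\not\subset\OO_p$. Let $h\in B_\Sigma^\times=\prod_{p\in\Sigma}B_p^\times$, and let $K_\Sigma$ be the kernel of $\psi\circ Q$ on $\OO_\Sigma^\times$. Take for $\varphi'$ the characteristic function of
\[
K_\Sigma h^{-1}\OO_{E,\Sigma}^\times\times\prod_{p\notin\Sigma}\OO_p.
\]
The series $\sum\psi(n)n^{-s}T_n$ converges absolutely for $\re s>3/2$. By \eqref{eq:hecke}, the right--hand side of \eqref{eq:GJ} is thus a positive rational multiple of
\[
\frac1\pi\int_{\gamma_E(h)}\mathcal T\mathcal L_\psi\omega,\qquad
\mathcal T\coloneqq\prod_{p\in\Sigma,\ p\nmid DNN_\psi}\big(1-\psi(p)p^{-2}T_p+p^{-3}\big).
\]
The operator $\mathcal T$ is rational and invertible. By \eqref{eq:hecke} it preserves the span of the $\gamma_E(h)$ with $h\in B_\Sigma^\times$. So the theorem holds for every $\gamma$ in that span. As $E$ and $\Sigma$ vary, these spans generate $\mathcal H_\psi$.
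\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro}]
(1) The forms $\omega_h$ define a non--zero vector $\mathbf v_\infty\otimes\mathbf v$ in the automorphic representation of $B^\times/\Q^\times$ which corresponds to $f\otimes\psi$. Here $\mathbf v_\infty$ has lowest weight in the discrete series of weight two. We use the following theorem of Waldspurger \cite{Wa1,Wa2}: if the central $L$--value of such a representation is non--zero, then for some quadratic field $E\subset B$ the period over $E^\times\mathbb A^\times\backslash\mathbb A_E^\times$ is a non--zero functional on it. (The theta lift to the metaplectic group is non--zero, and its Fourier coefficients are given by these periods.)

The field $E$ is real, since the discrete series has no vector of weight zero. By local uniqueness the functional is the product of an archimedean and a finite part. After conjugation by $(e_1,e_2)$, the archimedean part is integration over $\R^\times$ in the Kirillov model. There $\mathbf v_\infty$ is the function $|t|e^{-2\pi|t|}$ on a half--line, so its integral is non--zero. By irreducibility, the finite part is non--zero on the translate of $\mathbf v$ by some $h$. This says that $\int_{\gamma_E(h)}\omega\ne0$. Now $\mathcal L_\psi\omega=L^*(f,\psi,2)\omega$, and the Euler product converges absolutely at $s=2$. So (1) follows from Theorem \ref{thm:main}.

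(2) Complex conjugation splits $H^1(X(\C),\R)$ into two eigenspaces, each of dimension equal to the genus $g_X$ of $X$. Fix a sign $\epsilon$. Let $V_\epsilon$ be the real span of the regulators in Theorem \ref{thm:main}, for all $\psi$ with $\psi(-1)=\epsilon$. It lies in the eigenspace with eigenvalue $-\epsilon$. It suffices to show that no holomorphic $\omega\ne0$ pairs to zero with $V_\epsilon$, since this forces $\dim V_\epsilon\ge g_X$.

Suppose that $\omega$ does, and let $\omega_f\neq0$ be one of its Hecke eigencomponents. Let $N_f$ be the level of $f$ and $w_f$ its root number. For $N_\psi$ coprime to $N_f$, the root number of $f\otimes\psi$ is $w_f\psi(-N_f)$. Any prime $p\mid D$ divides $N_f$ exactly once. By prescribing $\psi(p)$ we can thus make this root number $+1$, while keeping $\psi(-1)=\epsilon$. By \cite[Theorem B]{FH}, some quadratic character $\psi$ with the same local components at $\infty$ and at the primes dividing $N_f$ satisfies $L(f\otimes\psi,1)\ne0$.

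By assumption $\int_\gamma\mathcal L_\psi\omega=0$ for all $\gamma\in\mathcal H_\psi$. The space $\mathcal H_\psi$ is stable under almost all $T_p$, and the projection to $\omega_f$ is a polynomial in these operators. Hence $L^*(f,\psi,2)\int_\gamma\omega_f=0$ for all $\gamma\in\mathcal H_\psi$. This contradicts the non--vanishing established in the proof of (1).
\end{proof}

\begin{thebibliography}{99}
\bibitem{Be} A. Beilinson, \emph{Higher regulators and values of $L$--functions}, J. Soviet Math. \textbf{30} (1985), 2036--2070.
\bibitem{Bo1} R. Borcherds, \emph{Automorphic forms with singularities on Grassmannians}, Invent. Math. \textbf{132} (1998), 491--562.
\bibitem{Bo2} R. Borcherds, \emph{Correction to ``The Gross--Kohnen--Zagier theorem in higher dimensions''}, Duke Math. J. \textbf{105} (2000), 183--184.
\bibitem{BF} J. H. Bruinier and J. Funke, \emph{On two geometric theta lifts}, Duke Math. J. \textbf{125} (2004), 45--90.
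\bibitem{De} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book, Institut Fourier, 2012.
\bibitem{Ef} I. Efrat, \emph{The Selberg trace formula for $\mathrm{PSL}_2(\R)^n$}, Mem. Amer. Math. Soc. \textbf{65} (1987), no. 359.
\bibitem{FH} S. Friedberg and J. Hoffstein, \emph{Nonvanishing theorems for automorphic $L$--functions on $\GL(2)$}, Ann. of Math. \textbf{142} (1995), 385--423.
\bibitem{vdG} G. van der Geer, \emph{Hilbert modular surfaces}, Springer, 1988.
\bibitem{Go} E. Gottschling, \emph{Explizite Bestimmung der Randfl\"achen des Fundamentalbereiches der Modulgruppe zweiten Grades}, Math. Ann. \textbf{138} (1959), 103--124.
\bibitem{Ig} J. Igusa, \emph{On Siegel modular forms of genus two (II)}, Amer. J. Math. \textbf{86} (1964), 392--412.
\bibitem{KM} S. Kudla and J. Millson, \emph{Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables}, Publ. Math. IH\'ES \textbf{71} (1990), 121--172.
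\bibitem{Li} Y. Liu, \emph{Motivic generating functions and $L$--derivatives of cohomological automorphic representations}, arXiv:2611.10478, preprint (2026).
\bibitem{Ma1} S. Ma, \emph{Quasi--pullback of Borcherds products}, Bull. Lond. Math. Soc. \textbf{51} (2019), 1061--1078.
\bibitem{Ma2} S. Ma, \emph{Borcherds products approximating Gersten complex}, arXiv:2601.13643, preprint (2026).
\bibitem{PS} I. Piatetski-Shapiro, \emph{On the Saito--Kurokawa lifting}, Invent. Math. \textbf{71} (1983), 309--338.
\bibitem{Ra} D. Ramakrishnan, \emph{Higher regulators on quaternionic Shimura curves and values of $L$--functions}, Contemp. Math. \textbf{55}, Part I (1986), 377--387.
\bibitem{SS} N. Schappacher and A. Scholl, \emph{Beilinson's theorem on modular curves}, in: Beilinson's conjectures on special values of $L$--functions, Academic Press, 1988, 273--304.
\bibitem{Sh1} G. Shimura, \emph{Construction of class fields and zeta functions of algebraic curves}, Ann. of Math. \textbf{85} (1967), 58--159.
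\bibitem{Sh2} G. Shimura, \emph{On the Fourier coefficients of modular forms of several variables}, Nachr. Akad. Wiss. G\"ottingen Math.--Phys. Kl. II (1975), 261--268.
\bibitem{Sr} R. Sreekantan, \emph{Algebraic cycles and values of Green's functions}, arXiv:2208.08325, preprint (2022).
\bibitem{Wa1} J.-L. Waldspurger, \emph{Sur les valeurs de certaines fonctions $L$ automorphes en leur centre de sym\'etrie}, Compositio Math. \textbf{54} (1985), 173--242.
\bibitem{Wa2} J.-L. Waldspurger, \emph{Correspondances de Shimura et quaternions}, Forum Math. \textbf{3} (1991), 219--307.
\end{thebibliography}
\end{document}
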